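# The diameter of a random Cayley graph of an arbitrary finite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic diameter and typical distance of the Cayley graph of any finite group $G$ with $k$ random generators, whenever $k\gg\log|G|$ and $\log k\ll\log|G|$. The answer is an explicit formula in the abelianizations of the subgroups of $G$. The same formula gives the mixing time, and for many groups it remains valid with $o(\log|G|)$ generators. We also show that, among groups of order at most $2^b$, the walk on $\mathbb Z_2^b$ is asymptotically the farthest from equilibrium at every time.

## 1. Introduction

Let $G$ be a finite group and $L=\log|G|$. Let $Z_1,\dots,Z_k$ be independent uniform elements of $G$, and let $G_k$ be the resulting Cayley graph. All results hold for both directed and undirected graphs. Limits are taken along sequences of pairs $(G,k)$, and $C$ denotes absolute constants.

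### Previous results

For $k\gg L$ and $\log k\ll L$, the best general bounds on the diameter are, with high probability,
$$(1-o(1))\frac{L}{\log k}\le \operatorname{diam}G_k\le(1+o(1))\frac{L}{\log(k/L)}.\tag{1}$$
The lower bound comes from counting words. The upper bound goes back to Dou and Hildebrand [DH] and Roichman [R]; see [HO1] for this form. For $k=L^\alpha$ the bounds differ by the factor $\alpha/(\alpha-1)$, and for $k=L^{1+o(1)}$ they have different orders.

Following a suggestion of Benjamini, Hermon and Olesker-Taylor studied the typical distance and the diameter. They determined both for abelian groups, and obtained results for certain nilpotent groups [HO1, HO2]. Related work on diameters includes [CMS, DS]. The problem for general groups has remained open.

Cutoff times are known explicitly for abelian groups [HO3], certain nilpotent groups [HO2, HH], and dihedral and virtually abelian groups [HR]. Zhu [Z] recently proved that cutoff occurs for every group when $k\ge2^{14}L$ and $\log k\ll L$. The cutoff time there is defined implicitly, through the expected entropy of the walk, and for $k\gg L$ it is shown to lie between the bounds in (1).

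### New results

For $H\le G$, let $H'$ be the derived subgroup and put $a(H)=\log|H/H'|$. Define
$$\boxed{\;T=T(G,k)=\max\left\{\frac{\log|G|}{\log k},\ \max_{H\le G}\frac{a(H)}{\log\bigl(1+k[G:H]/a(H)\bigr)}\right\},\;}$$
where subgroups with $a(H)=0$ are omitted.

**Theorem A.** *Suppose that $T\to\infty$ and $T=o(k)$. This holds for every group if $k\gg L$ and $\log k\ll L$. Then:*

1. *$\operatorname{diam}G_k/T\to1$ in probability. The same holds for the distance from the identity to a uniform element.*
2. *With high probability, simple random walk on $G_k$, in discrete or continuous time, has total variation cutoff at time $T$.*

Thus diameter, typical distance and mixing time agree to first order. In Section 6 we show that every intermediate constant in (1) occurs. We also show that for simple and symmetric groups, among others, all three quantities are asymptotic to $\log_k|G|$ as soon as $k\gg L/\log L$.

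The main algebraic input is the following theorem. Let $r_d(G)$ be the number of irreducible complex representations of degree at most $d$, and let $\operatorname{ab}_d(G)=\max\{|H/H'|:[G:H]\le d\}$.

**Theorem B.** *For every finite group $G$ and every integer $1\le d\le L$,*
$$-\log d\le\log r_d(G)-\log\operatorname{ab}_d(G)\le C\sqrt{dL}\,\log^3(2d).$$

Jezernik [J] proved that exponential growth of $\operatorname{ab}_d$ implies $r_d\le\exp(O(d\log d))$. Theorem A requires a comparison at a single $d$, with leading constant $1$ in the exponent.

When $k\asymp L$, the hypothesis $T=o(k)$ can fail. Our last result is a sharp universal bound that covers this range. Let $\overline{\mathrm{TV}}_{G,k}(t)$ be the expected total variation distance from uniformity of the rate-one continuous-time walk on $G_k$.

**Theorem C.** *If $|G|\le2^b$, $k-b\to\infty$ and $\log k=o(b)$, then*
$$\overline{\mathrm{TV}}_{G,k}(t)\le\overline{\mathrm{TV}}_{\mathbb Z_2^b,k}(t)+o(1)\qquad\text{uniformly in }t\ge0.$$

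Since $\mathbb Z_2^b$ has cutoff [W, HO3], this implies Wilson's conjecture [W, Conjecture 7], as formulated in [HO3]: to first order, $\mathbb Z_2^b$ has the largest mixing time. The nilpotent case is proved in [HO3]. Zhu [Z] has announced a proof of the conjecture as work in preparation, and I claim no priority for that first-order statement. Theorem C is stronger, since it also holds inside the cutoff window.

### Method and quoted results

Huang and Rao [HR], building on the entropic method of [HO3], analyse a virtually abelian group by moving the non-abelian part of a word to one side. What remains is a linear function of an auxiliary vector in a high-dimensional lattice. Counting values of this vector gives a lower bound, and a collision estimate gives an upper bound. We attach such a vector to *every* subgroup of an arbitrary group, and prove that these vectors, together with the count of words, give the only obstructions.

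We use standard Clifford theory and the monomiality of nilpotent groups [I]. We also use two results that depend on the classification of finite simple groups. Theorem C uses neither.

* **Collins [Co].** For $d\ge71$, every finite subgroup of $\mathrm{GL}_d(\mathbb C)$ has an abelian normal subgroup of index at most $(d+1)!$. Hence the bound $(d+71)!$ holds for all $d$.
* **Liebeck–Pyber–Shalev [LPS].** A group of order $q$ has at most $Cq^{3/2}$ maximal subgroups.

## 2. The lower bound in Theorem A

**Lemma 1.** *Let $z_1,\dots,z_k\in G$, and let $\mathcal B_t$ be the set of values of words of length at most $t$ in the $z_i^{\pm1}$. If $H\le G$ has index $u$, then*
$$\frac{|\mathcal B_t|}{|G|}\le e^{-a(H)}\binom{2ku+t}{t}.$$

*Proof.* Choose a representative $s_v$ of each right coset $v$ of $H$, with $s_H=1$. The Schreier graph on these cosets has $ku$ directed edges $(v,i)$, from $v$ to $vz_i$. Label this edge by $\gamma_{v,i}=s_vz_is_{vz_i}^{-1}\in H$.

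A word with value $g$ traces a path from $H$ to $Hg$. Let $F\in\mathbb Z^{ku}$ record the signed number of crossings of each edge. This is the auxiliary vector. Telescoping gives $g=hs_{Hg}$, where $h\in H$ and
$$h\equiv\prod_{v,i}\gamma_{v,i}^{F(v,i)}\pmod{H'}.$$
Each $F$ therefore accounts for at most $u|H'|=e^{-a(H)}|G|$ elements. At most $\binom{2ku+t}{t}$ vectors satisfy $\|F\|_1\le t$. ∎

Assume the hypotheses of Theorem A. For a subgroup $H$ of index $u$, put $y=ku/a(H)$. Since $a(H)\ge k/y$, the definition of $T$ gives $y\log(1+y)\ge k/T$. Thus $y\to\infty$ uniformly in $H$. In particular, $T=o(L)$.

Fix $0<\varepsilon<1$ and let $t=\lfloor(1-\varepsilon)T\rfloor$. If $T=L/\log k$, then $|\mathcal B_t|\le(2k+1)^t=o(|G|)$. Otherwise $T=a(H)/\log(1+y)$ for some $H$. Then $a(H)\to\infty$ and $ku/t=O(y\log y)$, so
$$\log\binom{2ku+t}{t}\le t\log\bigl(e(1+2ku/t)\bigr)\le(1-\varepsilon+o(1))a(H).$$
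Lemma 1 again gives $|\mathcal B_t|=o(|G|)$.

This proves the lower bounds on diameter, typical distance and discrete mixing time, for every choice of generators.

## 3. A collision estimate

For a probability measure $\nu$ on $G$, write $\chi^2(\nu)=|G|\sum_g(\nu(g)-1/|G|)^2$. Write $d_\rho$ for the degree of $\rho$, and $(n)_m=n(n-1)\cdots(n-m+1)$.

**Lemma 2.** *Fix $m\le n$ and $c_0,\dots,c_m\in G$. Given independent uniform $Z_1,\dots,Z_n$, let $\nu_Z$ be the law of*
$$c_0Z_{i_1}c_1Z_{i_2}\cdots Z_{i_m}c_m,$$
*where $(i_1,\dots,i_m)$ is a uniform sequence of distinct indices. Then*
$$\mathbb E\chi^2(\nu_Z)\le\Sigma(n,m):=\frac1{(n)_m}\sum_{\rho\ne1}d_\rho^2\prod_{j=1}^m\Bigl(1+\frac j{d_\rho}\Bigr),$$
*where the sum is over nontrivial irreducible representations.*

The calculation is a variant of the Frobenius–Mednykh formula for surface words.

*Proof.* Take all representations unitary. Let $w_{\mathbf i}$ be the product associated with an index sequence $\mathbf i$. By Plancherel's formula,
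$$\chi^2(\nu_Z)=\frac1{(n)_m^2}\sum_{\rho\neq1}d_\rho\sum_{\mathbf i,\mathbf i'}\operatorname{tr}\bigl(\rho(w_{\mathbf i})\rho(w_{\mathbf i'})^*\bigr).$$
If $\mathbf i$ and $\mathbf i'$ have different underlying sets, some generator occurs exactly once in the trace, and the expectation is zero.

Otherwise, relabel so that $\mathbf i=(1,\dots,m)$ and $\mathbf i'=(\pi(1),\dots,\pi(m))$. Extend $\pi$ to $\mathbb Z/(m+1)$ by $\pi(0)=0$. Put $d=d_\rho$ and $Q_j=\rho(c_j)$. Schur orthogonality states that
$$\mathbb E\,\rho(Z)_{xy}\overline{\rho(Z)_{x'y'}}=\delta_{xx'}\delta_{yy'}/d.$$
So the expected trace equals
$$d^{-m}\sum_{\substack{x_0,\dots,x_m\\y_0,\dots,y_m}}\ \prod_{j\in\mathbb Z/(m+1)}(Q_j)_{y_j,x_{j+1}}\overline{(Q_j)_{y_{\pi(j)},x_{\pi(j+1)}}}.$$

Let $\sigma(j)=j+1$. The unconjugated factors join $y_j$ to $x_{\sigma(j)}$, and the conjugated factors join $y_j$ to $x_{\pi\sigma\pi^{-1}(j)}$. The sum therefore factors over the cycles of
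$$\tau_\pi=(\pi\sigma\pi^{-1})^{-1}\sigma.$$
Each cycle contributes the trace of a unitary matrix, which has modulus at most $d$.

Since $\pi(0)=0$, the map $\pi\mapsto\tau_\pi$ is injective. Hence the sum over $\pi$ of the moduli of the expected traces is at most
$$d^{-m}\sum_{\tau\in S_{m+1}}d^{\,\mathrm{cycles}(\tau)}=d^{-m}\,d(d+1)\cdots(d+m).$$
There are $(n)_m$ choices of $\mathbf i$, and the lemma follows. ∎

## 4. Proof of Theorem B

If $[G:H]\le d$, every linear character of $H$ lies under an irreducible representation of $G$ of degree at most $d$. Each such representation lies over at most $d$ of these characters. Thus, for all $d$,
$$\operatorname{ab}_d(G)\le d\,r_d(G).\tag{2}$$

For the upper bound, we first treat virtually abelian groups and then reduce to that case. We will use the fact that $\operatorname{ab}_d$ does not increase on passing to a quotient.

### 4.1 Virtually abelian groups

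**Lemma 3.** *Let $A$ be a central subgroup of index $q$ in a finite group $H$. At most $|H/H'|\,q^{2\log_2f}$ characters of $A$ lie under irreducible representations of $H$ of a given degree $f$.*

*Proof.* Call these characters *admissible*. For $A\le S\le H$, let $\Lambda_S$ be the group of characters of $A$ that extend to linear characters of $S$. It is the annihilator of $A\cap S'$. Also, $|\Lambda_H|\le|H/H'|$.

Taking determinants shows that $\lambda^f\in\Lambda_H$ for admissible $\lambda$. Taking the determinant of an induced representation shows that $\mu^{[H:S]}\in\Lambda_H$ for $\mu\in\Lambda_S$.

For each prime $p\mid f$, fix a Sylow $p$-subgroup $S_p/A$ of $H/A$, of order $q_p$. Suppose that two admissible characters agree modulo $\Lambda_{S_p}$ for every $p\mid f$. The order of their ratio modulo $\Lambda_H$ then divides $f$ and every $[H:S_p]$, so it is $1$. Since $\prod_pq_p\le q$, it suffices to show that the admissible characters meet at most $q_p^{2\log_2f}$ cosets of $\Lambda_{S_p}$.

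The group $S_p$ is nilpotent. An admissible $\lambda$ therefore lies under an irreducible representation of $S_p$ induced from a linear character of a subgroup $V$ of index at most $f$. The induced character does not vanish on the central subgroup $A$. Hence $A\le V$ and $\lambda\in\Lambda_V$.

There is a chain $S_p=V_0>V_1>\dots>V_j=V$, with $j\le\log_2f$, in which each term is normal of index $p$ in the preceding one. Each $V_i/A$ has at most $q_p$ homomorphisms to $\mathbb Z/p$, including the trivial one. So there are at most $q_p^{\log_2f}$ choices of $V$.

Take $g\in V_i\setminus V_{i+1}$. Modulo $V_{i+1}'$, the group $V_i'$ is the image of the homomorphism $x\mapsto[x,g]$ on $V_{i+1}$. This homomorphism kills $A$, so $[V_i':V_{i+1}']\le q_p$. Consequently
$$[\Lambda_V:\Lambda_{S_p}]=[A\cap S_p':A\cap V']\le[S_p':V']\le q_p^{\log_2f}.$$
Multiplying the two counts proves the lemma. ∎

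**Lemma 4.** *If $G$ has an abelian normal subgroup $A$ of index $q$, then*
$$r_d(G)\le(2q)^{C\log(2d)}\operatorname{ab}_d(G).$$

*Proof.* An irreducible $\rho$ of degree at most $d$ lies over some character $\lambda$ of $A$. The stabilizer $H\ge A$ of $\lambda$ has index at most $d$. It is reached from $G$ by at most $\log_2d$ passages to a maximal subgroup. By [LPS], there are at most $(Cq^{3/2})^{\log_2d}$ choices of $H$.

By Clifford theory, $\lambda$ lies under an irreducible representation of $H/[A,H]$ of degree at most $d$. The image of $A$ is central in this group. By Lemma 3, each $H$ allows at most $d\,q^{2\log_2d}\operatorname{ab}_d(G)$ choices of $\lambda$.

Finally, $\rho$ is a constituent of $\operatorname{Ind}_A^G\lambda$, so there are at most $q$ choices of $\rho$ for each $\lambda$. ∎

### 4.2 Halving the degree

**Lemma 5.** *Let $M\trianglelefteq G$, and let $\theta$ be an irreducible representation of $M$ that is not both linear and $G$-invariant. Suppose that $X\ge1$ irreducible representations of $G$ of degree at most $d$ lie over $\theta$. Then there are a finite group $\widetilde H$ and an integer $1\le d'\le d/2$ such that*
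$$d'|\widetilde H|\le d|G|,\qquad X\le r_{d'}(\widetilde H),\qquad\operatorname{ab}_{d'}(\widetilde H)\le d\operatorname{ab}_d(G).$$

*Proof.* Let $H$ be the stabilizer of $\theta$, and put $u=[G:H]$ and $f=d_\theta$. Then $2\le uf\le d$. Put $d'=\lfloor d/(uf)\rfloor$ and
$$\widetilde H=\{(h,U)\in H\times\mathrm{SL}_f(\mathbb C):U\theta(x)U^{-1}=\theta(hxh^{-1})\text{ for all }x\in M\}.$$
By Schur's lemma, $\widetilde H\to H$ is onto with kernel of order $f$. This gives the first inequality. It also gives the third, because a subgroup of index at most $d'$ in $\widetilde H$ has image of index at most $ud'\le d$ in $G$.

Each representation being counted is induced from an irreducible $\psi$ of $H$ whose restriction to $M$ is a multiple of $\theta$. Let $\widetilde H$ act on $W=\operatorname{Hom}_M(\theta,\psi)$ by $\phi\mapsto\psi(h)\phi U^{-1}$, and on $\mathbb C^f$ by $U$. Evaluation is an equivariant isomorphism $W\otimes\mathbb C^f\cong\psi$. Thus $W$ is irreducible, has dimension at most $d'$, and determines $\psi$. This gives the second inequality. ∎

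### 4.3 The dichotomy

We use the following **averaging principle** twice. Let $X$ be a random subset of a finite set $\Omega$ that always has size at least $\beta|\Omega|$. Call a point *popular* if it lies in $X$ with probability at least $\beta/20$. The expected number of unpopular points in $X$ is at most $\beta|\Omega|/20$. Hence, for some value of $X$, at least $19/20$ of its points are popular.

Put $\Delta(G,d)=\log\bigl(r_d(G)/\operatorname{ab}_d(G)\bigr)$.

**Proposition 6.** *Let $d\ge2$ and $0<\eta\le1$, and put $E=\eta\log|G|+C\eta^{-1}d\log^2(2d)$. Either $\Delta(G,d)\le E$, or*
$$\Delta(G,d)\le E+\Delta(\widetilde H,d')$$
*for some finite group $\widetilde H$ and integer $1\le d'\le d/2$ with $d'|\widetilde H|\le d|G|$.*

Step 1 below is analogous to passing to a spread family in [ALWZ]. Steps 2 and 3 are in the spirit of Neumann's work on commuting probability [N].

*Proof.* **Step 1: large normal subgroups rarely lie in the kernel.** Choose $N\trianglelefteq G$ maximizing $|N|^\eta r_d(G/N)$. Then
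$$\Delta(G,d)\le\eta\log|G|+\Delta(G/N,d).$$
Replace $G$ by $G/N$. It remains to prove the dichotomy with error $C\eta^{-1}d\log^2(2d)$.

Let $\rho$ be uniform among the irreducible representations of degree at most $d$. By maximality,
$$\mathbb P(M\le\ker\rho)\le|M|^{-\eta}\qquad\text{for every }M\trianglelefteq G.\tag{3}$$
Put $J=(d+71)!$ and $K=(20J^2)^{1/\eta}$, so that $\log K\le C\eta^{-1}d\log(2d)$.

**Step 2: a subgroup with scalar commutators.** By [Co], each $\rho$ has a subgroup $B_\rho\trianglelefteq G$ of index at most $J$ with $\rho(B_\rho)$ abelian. Apply the averaging principle to $B_\rho\times B_\rho\subseteq G\times G$, with $\beta=J^{-2}$. We obtain a fixed $B\trianglelefteq G$ of index at most $J$ such that at least $19/20$ of the pairs in $B\times B$ are popular.

For a popular pair $(x,y)$, the normal closure $M$ of $[x,y]$ lies in $\ker\rho$ with probability at least $1/(20J^2)$. By (3), $|M|\le K$.

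Suppose that, for some popular pair, $\rho([x,y])$ is non-scalar with probability at least $1/20$. For these $\rho$, no constituent of $\rho|_M$ is both linear and $G$-invariant. One such constituent lies under at least $r_d(G)/(20K)$ of them. Lemma 5 now gives the second alternative, with error $\log(20Kd)$.

Assume from now on that there is no such pair. For uniform $x,y\in B$, independent of each other and of $\rho$,
$$\mathbb P\bigl(\rho([x,y])\text{ is non-scalar}\bigr)\le1/10.$$
Two uniform elements of a nonabelian group fail to commute with probability at least $1/4$. Apply this to $\rho(B)$ modulo scalars. It follows that the set $\mathcal R_1$ of those $\rho$ for which $\rho(B')$ consists of scalars satisfies $|\mathcal R_1|\ge r_d(G)/2$.

**Step 3: a subgroup with abelian image.** For $\rho\in\mathcal R_1$ and $x,y\in B$, write $\rho([x,y])=\omega_\rho(x,y)I$. The form $\omega_\rho$ is alternating, multiplicative in each variable, and invariant under conjugation by $G$. Its radical
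$$R_\rho=\{x\in B:\omega_\rho(x,\cdot)=1\}$$
is therefore normal in $G$.

The matrices $\rho(x)$, for $x$ in distinct cosets of $R_\rho$, are eigenvectors for conjugation by $B$ with distinct characters. They are linearly independent, so $[B:R_\rho]\le d^2$.

Apply the averaging principle to $R_\rho\subseteq B$, with $\rho$ uniform in $\mathcal R_1$ and $\beta=d^{-2}$. We obtain a fixed $R\trianglelefteq G$, of index at most $d^2$ in $B$, in which at least $19/20$ of the elements are popular.

For popular $x$, let $M_x\le B'$ be the normal closure in $G$ of $\{[x,y]:y\in B\}$. It lies in the kernel of at least $r_d(G)/(40d^2)$ of our representations. So (3) gives $|M_x|\le K$. Each $\rho\in\mathcal R_1$ acts on $M_x$ by a linear character, which determines $\omega_\rho(x,\cdot)$. Every element of $R$ is a product of two popular elements. Therefore:

> For each $x\in R$, the character $\omega_\rho(x,\cdot)$ has at most $K^2$ possibilities as $\rho$ ranges over $\mathcal R_1$.

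Let $s=\lceil8\log_2d\rceil$, and choose $x_1,\dots,x_s$ independently and uniformly from $R$. For each $\rho\in\mathcal R_1$, they generate $R/(R\cap R_\rho)$ with probability at least $1/2$. Indeed, this group has order at most $d^2$, and each sample at least doubles a proper subgroup with probability at least $1/2$. The expected number of samples needed is thus at most $4\log_2d$, and Markov's inequality applies.

Fix $x_1,\dots,x_s$ that work for at least half of $\mathcal R_1$. Among these representations there is a set $\mathcal R_2$, with
$$|\mathcal R_2|\ge r_d(G)/(4K^{2s}),$$
on which every $\omega_\rho(x_i,\cdot)$ is independent of $\rho$. For $\rho\in\mathcal R_2$, define
$$A=\{y\in R:\omega_\rho(x_i,y)=1\ \text{for all }i\}=\{y\in R:\omega_\rho(x,y)=1\ \text{for all }x\in R\}.$$

The first description shows that $A$ does not depend on $\rho$. The second shows that $A\trianglelefteq G$, that $\rho(A)$ is abelian, and that $A\ge R\cap R_\rho$. In particular, $[G:A]\le Jd^4$.

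Every member of $\mathcal R_2$ factors through $G/A'$. Applying Lemma 4 to this quotient gives
$$r_d(G)\le4K^{2s}(2Jd^4)^{C\log(2d)}\operatorname{ab}_d(G).$$
This is the first alternative. ∎

To finish the proof of Theorem B, iterate Proposition 6 with the fixed value $\eta=\sqrt{d/L}$. Since $\Delta(\cdot,1)=0$, there are at most $\log_2d$ steps. Every group encountered has order at most $d|G|\le e^{2L}$. Each step therefore costs at most $C\sqrt{dL}\log^2(2d)$. ∎

## 5. The upper bound in Theorem A

Assume the hypotheses of Theorem A, and fix $0<\varepsilon\le1/2$.

**Lemma 7.** *Eventually, $\Sigma(n,m)\le e^{-T}$ for all $n\ge k/2$ and $(1+\varepsilon)T\le m\le3T$.*

*Proof.* Since $T=o(k)$, we have $(n)_m\ge(k/4)^m$. Put $\delta=\varepsilon/4$, so that $(1-\delta)(1+\varepsilon)\ge1+\varepsilon/2$.

*Large degrees.* If $d_\rho>T^{1-\delta}$, then $1+m/d_\rho\le4k^\delta$. Also, $\sum_\rho d_\rho^2=|G|\le k^T$. These representations contribute at most
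$$k^T(16k^{\delta-1})^m\le\exp\bigl(-(\varepsilon/2-o(1))T\log k\bigr)=o(e^{-T}).$$

*Small degrees.* Let $d\le T^{1-\delta}$ and $\ell_d=\log(kd/T)$. Then $\ell_d\ge\ell_1\to\infty$. All estimates below are uniform in $d$.

If $[G:H]\le d$ and $a(H)>0$, the definition of $T$ gives $a(H)\le T\log(1+kd/a(H))$. Considering the cases $a(H)\ge T$ and $a(H)<T$ separately, we get
$$\log\operatorname{ab}_d(G)\le T\log(1+kd/T)=(1+o(1))T\ell_d.$$

Theorem B applies because $d\le T=o(L)$. Since $L\le T\log k=T(\ell_1+\log T)$, its error term is at most
$$CT^{1-\delta/2}(\ell_1+\log T)^{1/2}\log^3(2T)=o(T\ell_d).$$
Thus $\log r_d(G)\le(1+o(1))T\ell_d$.

As $1+m/d\le4T/d$, the representations of degree $d$ contribute at most
$$d^2r_d(G)\Bigl(\frac{16T}{kd}\Bigr)^m\le\exp\bigl(-(\varepsilon-o(1))T\ell_d\bigr).$$
The sum over the at most $T$ values of $d$ is $o(e^{-T})$. ∎

**Diameter.** Let $n=\lceil k/2\rceil$ and $m=\lceil(1+\varepsilon)T\rceil$. Let $S$ be the set of products of $m$ of the generators $Z_1,\dots,Z_n$, with distinct indices.

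The proportion of $G$ outside the support of a probability measure $\nu$ is at most $\chi^2(\nu)$. Lemmas 2 and 7 and Markov's inequality therefore show that $|G\setminus S|\le e^{-T/2}|G|$ with probability at least $1-e^{-T/2}$.

Condition on $Z_1,\dots,Z_n$ for which this holds. By a union bound, the probability that the translates $SZ_i$, for $n<i\le k$, fail to cover $G$ is at most
$$|G|e^{-T\lfloor k/2\rfloor/2}\le\exp\bigl(T\log k-T\lfloor k/2\rfloor/2\bigr)\to0.$$
Hence $\operatorname{diam}G_k\le m+1$ with high probability. No inverses were used. Together with Section 2, this proves part 1.

**Mixing.** Run the discrete walk for $t=\lceil(1+2\varepsilon)T\rceil$ steps. Let $m$ be the number of steps whose generator index occurs at no other step. Since $\mathbb E(t-m)\le t^2/k=o(T)$, we have $(1+\varepsilon)T\le m\le3T$ with probability $1-o(1)$.

Condition on the positions, indices and signs of the other $t-m$ steps. The indices at the remaining $m$ positions form a uniform sequence of distinct indices from a set of size $n\ge k-t\ge k/2$. In the undirected case, their signs can be generated by assigning an independent sign to each of these $n$ indices. Condition on those signs too.

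All this conditioning is independent of $Z$. Once the generators with repeated indices are also fixed, the conditional law has the form in Lemma 2, because the inverse of a uniform element is uniform. By convexity, Cauchy–Schwarz and Lemma 7, the expected total variation distance at time $t$ is at most
$$o(1)+\tfrac12e^{-T/2}.$$

This proves part 2 in discrete time. The continuous-time statement follows because the distance is non-increasing and the Poisson number of steps is concentrated. ∎

## 6. Two consequences

**Corollary 8.** *Let $k=L^{\alpha+o(1)}$ with $\alpha>1$ fixed. For each $\beta\in(0,1)$ there are groups for which, in probability,*
$$\operatorname{diam}G_k\sim\frac{L}{(\alpha-1+\beta)\log L}.$$

*Proof.* Take $G=\mathbb Z_2^b\wr\mathbb Z_p$, with $p$ prime and $b$ chosen so that $p=L^{\beta+o(1)}$. The base group has index $p$ and $a(H)\sim L$, so its term in $T$ has the stated asymptotics. This exceeds $L/\log k$, and no subgroup of index at least $p$ gives an asymptotically larger term.

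Every irreducible degree of $G$ is $1$ or $p$. By (2), subgroups of index less than $p$ have $|H/H'|\le p|G/G'|=p^22^b=e^{o(L)}$. Their terms are $o(L/\log L)$. ∎

**Corollary 9.** *Suppose that $\max_Ha(H)/[G:H]\le L^{o(1)}$. If $k\gg L/\log L$ and $\log k\ll L$, then the diameter, typical distance and cutoff time of $G_k$ are all asymptotic to $\log_k|G|$.*

*Proof.* Every denominator in $T$ is at least $(1-o(1))\log k$. Hence $T\sim L/\log k$, which diverges and is $o(k)$. ∎

The hypothesis holds for nonabelian simple groups. A proper subgroup of index $u$ gives $|G|\le u!$, so $a(H)/u\le\min\{\log u,L/u\}\le\log L$. The same argument applies to $S_n$, apart from its two subgroups containing $A_n$, for which $a(H)\le\log2$.

## 7. Proof of Theorem C

The auxiliary vector here records the parity of the number of uses of each generator. It does not determine the position in a general group. We construct a conditioning under which it does, and under which distinct vectors collide with probability exactly $1/|G|$. This extends the mechanism of random subproducts [ER, P] and allows us to use Wilson's hashing argument [W].

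**Lemma 10.** *A rate-one Poisson process on $[0,s]$ conditioned to have even size can be coupled with one conditioned to have odd size, so that one is obtained from the other by deleting its earliest point.*

*Proof.* Let $\lambda$ be $e^s$ times the law of the unconditioned process. Thus $\lambda$ is Lebesgue measure on each ordered simplex, and gives mass $1$ to the empty set. The two conditioned laws have densities $1/\cosh s$ and $1/\sinh s$ on their supports.

For a nonempty configuration $\xi$ with earliest point $u$, put $f(\xi)=\sinh(s-u)$ if $|\xi|$ is even, and $f(\xi)=\cosh(s-u)$ if $|\xi|$ is odd. Give the pair $\{\xi,\xi\setminus\{u\}\}$ the weight
$$\frac{f(\xi)\,\lambda(d\xi)}{\sinh s\cosh s}.$$

A configuration can occur as the larger or the smaller member of a pair. Adding the two contributions gives, for even and odd configurations respectively,
$$\sinh(s-u)+\int_0^u\cosh(s-v)\,dv=\sinh s,$$
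$$\cosh(s-u)+\int_0^u\sinh(s-v)\,dv=\cosh s.$$
The first identity with $u=s$ covers the empty configuration. Both marginals are therefore correct. ∎

The case $t=0$ of the theorem is trivial, so fix $t>0$. Put $s=t/k$ and $p=(1-e^{-2s})/2$. After rescaling time, each generator is used at the points of an independent rate-one Poisson process on $[0,s]$. This process has odd size with probability $p$.

For each $i\le k$, independently sample a pair $(\Pi_i^0,\Pi_i^1)$ from Lemma 10, and let $u_i$ be the point at which its members differ. In the undirected case, attach independent signs to the points of $\Pi_i^0\cup\Pi_i^1$.

For $x\in\{0,1\}^k$, let $w_x$ be the word obtained by reading the processes $\Pi_i^{x_i}$ in time order. Let $X$ be independent of everything else, with law $\nu=\mathrm{Bernoulli}(p)^{\otimes k}$. Then $w_X$ has exactly the law of the word of the walk.

Condition on the pairs and signs. For $x\ne x'$, choose the index $i$ with $x_i\ne x_i'$ for which $u_i$ is latest. The two words agree after $u_i$, and neither uses letter $i$ before $u_i$. After their common suffix is cancelled, $Z_i$ occurs exactly once. Hence
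$$\mathbb P_Z\bigl(w_x(Z)=w_{x'}(Z)\bigr)=1/|G|.\tag{4}$$

Put $\mathcal I=-\log_2\nu(X)$ and fix $\omega>0$. Let $\mu$ be the image under $x\mapsto w_x(Z)$ of the restriction of $\nu$ to $\{x:\nu(x)\le2^{-b-\omega}\}$. Its total mass is $q=\mathbb P(\mathcal I\ge b+\omega)$. By (4),
$$\mathbb E\,|G|\sum_g\bigl(\mu(g)-q/|G|\bigr)^2\le|G|2^{-b-\omega}\le2^{-\omega}.$$
Cauchy–Schwarz and convexity give
$$\overline{\mathrm{TV}}_{G,k}(t)\le\mathbb P(\mathcal I<b+\omega)+2^{-\omega/2}.\tag{5}$$

On $\mathbb Z_2^b$ with given generators, the position is a function of the parity vector. At most $2^{b-\omega}$ vectors have $\nu(x)>2^{-b+\omega}$. Therefore
$$\overline{\mathrm{TV}}_{\mathbb Z_2^b,k}(t)\ge\mathbb P(\mathcal I<b-\omega)-2^{-\omega}.\tag{6}$$

It remains to show that $\mathbb P(|\mathcal I-b|\le\omega)\to0$ along any sequence of times. Write
$$\mathcal I=-k\log_2(1-p)+\gamma N,\qquad\gamma=\log_2\frac{1-p}{p},$$
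where $N$ is binomial with variance $v=kp(1-p)$. Note that $\mathbb E\mathcal I=kh(p)$, where $h$ is the binary entropy function. Passing to subsequences, there are three cases.

* **$v$ is bounded.** Then $kp=O(1)$, so $\mathbb E\mathcal I=O(\log k)=o(b)$. Markov's inequality gives the claim.
* **$v\to\infty$ and $\gamma^2v\to\infty$.** Each atom of $N$ has mass at most $C/\sqrt v$. The probability is thus at most $C(1+2\omega/\gamma)/\sqrt v\to0$.
* **$v\to\infty$ and $\gamma^2v$ is bounded.** Then $p\to1/2$ and $k(1-2p)^2=O(1)$. So $\mathcal I$ has mean $k-O(1)$ and bounded variance. Chebyshev's inequality gives the claim, since $k-b\to\infty$.

Subtracting (6) from (5), and then letting $\omega\to\infty$, proves Theorem C. ∎
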